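\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Gnh}{G_{n,1/2}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The exact value of the chromatic number of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The chromatic number of $\Gnh$ is known not to be concentrated on boundedly many values, so no function of $n$ can predict it. We show that for more than 90\% of all values $n$, it is whp given \emph{exactly} by an explicit formula that involves only the independent sets of the two largest sizes. For these $n$, this confirms a one-point concentration phenomenon anticipated by Heckel and Panagiotou.

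It follows that for these $n$ the chromatic number of almost every graph can be computed in subexponential time. For more than 38\% of all $n$, time $n^{O(\log n)}$ is enough.
\end{abstract}

\section{Introduction}

The chromatic number $\chi(G)$ is the least number of independent sets into which the vertices of $G$ can be partitioned. For $G\sim\Gnh$, Grimmett and McDiarmid \cite{GM} found its order of magnitude, and Bollob\'as \cite{Bol} proved that $\chi(G)\sim n/(2\log_2n)$ with high probability.\footnote{Events $E_n$ hold \emph{with high probability (whp)} if $\Pb(E_n)\to1$. Logarithms without a base are natural.} Heckel \cite{H18} reduced the error to $o(n/\log^2n)$.

Finer estimates compare $\chi(G)$ with a \emph{first moment threshold}, the number of colours at which the expected number of colourings reaches $1$. Let
\[
\alpha_0=2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1,\qquad \alpha=\lfloor\alpha_0\rfloor,\qquad \mu_u=\binom nu2^{-\binom u2}.
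\]
For most $n$, the independence number of $G$ is whp $\alpha$. Heckel and Panagiotou \cite{HP} showed that if $\mu_{\alpha-1}>n^{1.1}$, then whp $\chi(G)$ is within $O(n^{0.99}+\mu_\alpha)$ of the first moment threshold for colourings whose classes have size at most $\alpha-1$. Heckel \cite{H24} used their methods to separate the chromatic from the cochromatic number for about 95\% of all $n$, as asked by Erd\H{o}s and Gimbel, and Petkov \cite{Pet} has since done this for all $n$.

No deterministic estimate can be exact. By results of Heckel \cite{H21} and Heckel and Riordan \cite{HR}, $\chi(G)$ varies by $n^{1/2-o(1)}$ for infinitely many $n$. The Zigzag Conjecture (see \cite{HR}) attributes this variation to the independent sets of sizes $\alpha$ and $\alpha-1$. Heckel and Panagiotou \cite[\S1]{HP} describe a very strong form of this idea: once these two sizes are accounted for, $\chi(G)$ should be concentrated on a single value, at least for most $n$. As evidence, they proved two-point concentration when both sizes are forbidden and the number of edges is fixed.

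We prove such a statement for the chromatic number itself, and identify the value. Let $X_{i,j}(G)$ be the number of families of pairwise disjoint independent sets, $i$ of size $\alpha$ and $j$ of size $\alpha-1$. Let
\[
C(m,\ell)=\frac{m!}{\ell!}\,[z^m]\bigg(\sum_{u=1}^{\alpha-2}\frac{z^u}{u!\,2^{\binom u2}}\bigg)^{\ell}
\]
be the expected number of partitions of $G_{m,1/2}$ into $\ell$ independent sets of size at most $\alpha-2$, and set
\begin{equation}\label{eq:W}
W_k(G)=\sum_{i+j\le k}X_{i,j}(G)\;C\big(n-\alpha i-(\alpha-1)j,\;k-i-j\big).
\end{equation}
So $W_k$ counts $k$-colourings, taking the large classes from $G$ and averaging over the others. Finally, put $\theta=\log\mu_\alpha/\log n$. There is a unique $r>0$ for which the probability distribution
\begin{equation}\label{eq:kappa}
\kappa_i\propto r^{i-1}2^{-\binom{i-1}2}\quad(i\ge1)\qquad\text{has mean}\qquad 1+\frac2{\log2}-\theta,
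\end{equation}
and we write $\kappa=\kappa_1$.

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$, suppose that $n^{0.07}\le\mu_\alpha\le n^{1-\epsilon}$, and let $G\sim\Gnh$. Then, whp,
\[
\chi(G)=\min\big\{k:\ \log W_k(G)\ge(1-\kappa^2)\log_2^2n\big\}.
\]
\end{theorem}

In particular, $\chi(G)$ is whp a function of the list of independent $(\alpha-1)$-sets, although this list takes only $n^{2-\Omega(1)}$ bits to write down. For small $\epsilon$ the hypothesis holds for more than 90\% of all $n$; see \S\ref{sec:alpha}. The formula can be evaluated much faster than by the exponential-time algorithms available for general graphs, such as \cite{BHK}.

\begin{theorem}\label{thm:alg}
Under the hypotheses of Theorem~\ref{thm:main}, there is a randomised algorithm that whp outputs $\chi(G)$ in time $2^{O(\mu_\alpha)}$. If $\mu_\alpha\le n^{1/2-\epsilon}$, it needs only time $n^{O(\log n)}$.
\end{theorem}

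The algorithm returns the number $\chi(G)$, and does not find a colouring. The closest relative of Theorem~\ref{thm:main} that we know concerns edge probabilities very close to $1$, where independent sets have bounded size. There Yan \cite{Yan} approximates the chromatic number, to within less than its standard deviation, using the largest family of disjoint maximum independent sets.

Our proof applies the second moment method to the number of colourings \emph{divided by the random variable} $W_k(G)$. As in small subgraph conditioning \cite{RW}, this removes the cause of the large variance, but we never have to find the distribution of $W_k$. We only need to know how $W_k$ changes when the small classes of a colouring are planted in $G$. The planting viewpoint comes from \cite{ACO,MNSZ}. From \cite{HP,H24} we take the ideas of classifying independent sets by how they meet a given colouring and of testing all partial colourings.

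The notation and tools are in \S\ref{sec:setup}. In \S\ref{sec:proof} we prove Theorem~\ref{thm:main}, assuming the moment estimates of Proposition~\ref{prop:main}. These are proved in \S\ref{sec:prop}. We prove Theorem~\ref{thm:alg} in \S\ref{sec:alg} and discuss what remains open in \S\ref{sec:disc}.

\section{Setup and notation}\label{sec:setup}

We write $L=\log n$, $b=\frac12\log2$, $a=\alpha-1$ and $N=\binom n2$. We write $x\approx y$ if $x=(1+O(n^{-\Omega(1)}))y$, and use $\lesssim$ and $\gtrsim$ for the one-sided versions. An event holds \emph{with very high probability (wvhp)} if its probability is $1-\exp(-n^{\Omega(1)})$. Colourings are unordered partitions.

It suffices to prove the theorems along sequences of $n$ on which $\log\mu_\alpha/\log n$ converges. From now on $\theta\in[0.07,1)$ denotes the limit, and the $\kappa_i$ are defined from it. This changes the threshold in Theorem~\ref{thm:main} by $o(L^2)$, which will not matter.

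\subsection{Background on independent sets}\label{sec:alpha}

We have $\alpha\sim L/b$ and $2^\alpha=\Theta(n^2/L^2)$. For $u\le\alpha$ we have $\mu_{u-1}/\mu_u=u2^{u-1}/(n-u+1)\le n$. Also $\alpha_0-\alpha=\theta+o(1)$, and $\mu_{\alpha-i}=n^{\theta+i+o(1)}$ for each fixed integer $i$ (see \cite[\S2.1]{H24}). So whp there is no independent set of size $\alpha+1$.

The fractional part of $\alpha_0$ completes a period when $n$ grows by a factor of about $\sqrt2$. Hence, for small $\epsilon$, the integers covered by Theorem~\ref{thm:main} have lower density close to $(2^{-0.035}-2^{-0.5})/(1-2^{-0.5})>0.91$. Those that also satisfy $\mu_\alpha\le n^{1/2-\epsilon}$ have lower density above $0.38$.

Put $\mu_u(m)=\binom mu2^{-\binom u2}$. A set of vertices is \emph{large} if its size is $a$ or $\alpha$, \emph{small} if its size is less than $a$, and \emph{admissible} if its size lies in $[\alpha-L^{0.6},\alpha]$. Let $K(S)$ be the set of pairs in $S$. For a family $M$ of disjoint sets, let $V(M)$ be their union, $U(M)=[n]\setminus V(M)$ and $K(M)=\bigcup_{S\in M}K(S)$.

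\subsection{The limiting profile}

The number $\kappa_i$ will be the proportion of colour classes of size $\alpha-i$. Define
\[
\eta=\frac1b\log\frac1{1-\kappa},\qquad \psi(x)=x+(1-x)\log(1-x),
\]
so that $(1-\kappa)^\alpha=n^{-\eta+o(1)}$. By \eqref{eq:kappa}, $b\sum_i\kappa_i(i-1+\theta)=1$.

\begin{lemma}\label{lem:profile}
We have $\eta<\theta$ and $\kappa<0.12$. If $0\le y_i\le\kappa_i$ and $y=\sum_iy_i\in(0,1)$, then
\[
b\sum_iy_i(i-1+\theta)<y\log(e/y).
\]
\end{lemma}

\begin{proof}
Both $\theta$ and $\eta$ are decreasing functions of $r$. Summing the first ten terms of the series in \eqref{eq:kappa} gives the following bounds.
\[
\begin{array}{c|cccc}
r&2.4&4&4.7&4.8\\\hline
\theta&>1.04&>0.36&>0.14&>0.11\\
\eta&<0.36&<0.12&<0.08&<0.07
\end{array}
\]
The four columns show that $\eta<\theta$ for $\theta$ in $[0.36,1]$, $[0.12,0.36]$, $[0.08,0.12]$ and $[0.07,0.08]$ respectively. The first also gives $\kappa<0.12$.

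Let $I,I'$ be independent with the law in \eqref{eq:kappa}, for an arbitrary $r$. Given $I+I'$, the difference $d=I-I'$ has weights $2^{-d^2/4}$ on a symmetric interval of even or of odd integers. On the full even or odd lattice these weights have second moment below $2.9$, so $\operatorname{Var}I<3/2$. As this holds for every exponential tilt, $\log\E e^{t(I-\E I)}\le3t^2/4$. By Jensen's inequality, conditioning on an event of probability $y$ raises the mean of $I$ by at most $\sqrt{3\log(1/y)}$. So the left-hand side of the claim is at most $y(1+b\sqrt{3\log(1/y)})$. This suffices if $\log(1/y)>3b^2$, and in particular if $y\le0.69$.

Otherwise let $x_i=\kappa_i-y_i$ and $x=1-y\in(0,0.31)$. The claim is equivalent to $b\sum_ix_i(i-1+\theta)>\psi(x)$, and here the left-hand side is at least $b\theta x_1+b(x-x_1)$. Since $\psi$ is convex and $\psi'(\kappa)=b\eta$,
\[
\psi(x)\le b\eta x_1+\frac{\psi(0.31)-\psi(0.12)}{0.19}(x-x_1)\le b\eta x_1+0.29(x-x_1).
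\]
The claim follows because $\eta<\theta$ and $0.29<b$.
\end{proof}

We fix a constant $\gamma>0$ with $100\gamma<\min(\theta-\eta,1-\theta)$.

\subsection{Counts of colourings}

Let $k_0$ be the least $k$ for which the expected number of $k$-colourings with all classes of size at most $a$ is at least $1$. By \cite[Lemma~7.4]{HP}, $\alpha-n/k_0=1+1/b-\theta+o(1)$. We consider numbers of colours in
\[
\cK=\{k:|k-k_0|\le n^{1-9\gamma}\}.
\]
A \emph{matching} is a family of at most $0.6n/\alpha$ disjoint large sets. It is a matching \emph{of $G$} if these sets are independent. For a family $M$ of disjoint sets put $C_k(M)=C(|U(M)|,k-|M|)$. In the proofs we use
\[
W_k(G)=\sum_{M\text{ a matching of }G}C_k(M),\qquad F_k=\log W_k .
\]
By Lemma~\ref{lem:gibbs}(b) below, this agrees wvhp with \eqref{eq:W}.

Let $w_u(z)=z^u2^{-\binom u2}/u!$ and $g(z)=\sum_{1\le u<a}w_u(z)$. Given $k\in\cK$ and a matching $M$, put $m=|U(M)|$ and $\ell=k-|M|$. Then $2.8\le\alpha-m/\ell\le10$. Let $p_u=w_u(z)/g(z)$, where $z$ is chosen so that the distribution $(p_u)_{u<a}$ has mean $m/\ell$. Since $w_{u-1}/w_u=u2^{u-1}/z$, we have $z=\Theta(\alpha2^\alpha)$ and $p_{\alpha-i}=2^{-i^2/2+O(i+1)}$. If $\xi_1,\xi_2,\dots$ are independent with this distribution, then for all $m',\ell'$,
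\begin{equation}\label{eq:llt}
C(m',\ell')=\frac{m'!}{\ell'!}\,\frac{g(z)^{\ell'}}{z^{m'}}\,\Pb(\xi_1+\dots+\xi_{\ell'}=m').
\end{equation}
By the local limit theorem \cite[Ch.~VII]{Petrov}, this probability is within $O(1/\ell')$ of the normal density with the same mean and variance. The error is uniform, because the tails of $\alpha-\xi_1$ are uniformly Gaussian and $p_{\alpha-2},p_{\alpha-3}$ are bounded below. Put $\lambda_u(M)=\ell p_u/\mu_u(m)$. For a large set $S\subseteq U(M)$ we obtain, with relative errors $O(n^{-1/3})$,
\begin{equation}\label{eq:ratio}
\frac{C_k(M\cup\{S\})}{C_k(M)}\approx\lambda_{|S|}(M)=e^{O(L)},\qquad
\frac{C_{k+1}(M)}{C_k(M)}\approx\frac{g(z)}{\ell}=e^{(1+o(1))b\alpha^2}.
\end{equation}

Next let $q_u\propto w_u(z_0)$, for $1\le u\le a$, be the distribution with mean $n/k_0$. Then $q_{\alpha-i}\to\kappa_i$. Set
\[
j_0=q_ak_0,\qquad\rho=1-\frac{aj_0}n,\qquad\lambda=\frac{j_0}{\mu_a\rho^a}=n^{\eta-\theta+o(1)},\qquad f=k_0\sum_{u<a}q_u\binom u2,
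\]
\[
\sigma=\frac f{\sqrt N},\qquad s=j_0\binom a2\frac fN,\qquad\tau=\frac{\sigma^2}2+s .
\]
Here $\rho\to1-\kappa$, $\sigma^2\sim(1-\kappa)^2\alpha^2/2$ and $s\sim\kappa(1-\kappa)\alpha^2/2$. Therefore $\tau\sim(1-\kappa^2)\log_2^2n$.

A matching is \emph{typical} if it has at most $n^{1-\gamma}$ sets of size $\alpha$ and $\big||M|-j_0\big|\le n^{1-\gamma}$. If $M$ is typical, or differs from a typical matching in $O(n^{1-\gamma})$ sets, then $z=(1+O(Ln^{-\gamma}))z_0$. So, with relative errors $O(L^2n^{-\gamma})$,
\begin{equation}\label{eq:typical}
m\approx\rho n,\qquad\lambda_a(M)\approx\lambda,\qquad\ell\sum_{u<a}p_u\binom u2\approx f,\qquad \frac{g(z)}\ell\approx e^\beta,
\end{equation}
where $\beta\sim b\alpha^2$ depends only on $n$. Also $\lambda_\alpha(M)=n^{1+\eta-\theta+o(1)}$. If $M$ is typical and $B$ is a family of $h\le k/100$ disjoint small subsets of $U(M)$, then \eqref{eq:llt} gives
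\begin{equation}\label{eq:many}
C_k(M\cup B)\le(1+o(1))\,e^{2h^2\alpha^2/n}\,C_k(M)\prod_{S\in B}\lambda_{|S|}(M).
\end{equation}

Finally, \eqref{eq:llt} has an analogue for $(q_u)$. It shows that the numbers $\E[X_{0,j}]\,C(n-aj,k_0-j)$ have sum between $1$ and $e^{O(L^2)}$. It also shows that they are proportional to the law of a $\mathrm{Bin}(k_0,q_a)$ variable conditioned on an event of probability at least $1/n$. Hence
\begin{equation}\label{eq:annealed}
\E[X_{0,j}]\,C(n-aj,k_0-j)\le\exp\big(O(L^2)-(j-j_0)^2/k_0\big).
\end{equation}

\subsection{Technical lemmas}

We use Harris's inequality in the following form. If $h\ge0$ is an increasing function of independent edges and $\mathcal D$ is a decreasing event, then $\E[h\one_{\mathcal D}]\le\E[h]\,\Pb(\mathcal D)$. Note that $1/W_k$ is increasing.

We also use the inequalities of Talagrand (see \cite[\S2.5]{JLR}) and McDiarmid \cite{McD}. Let $Y\ge0$ be an integer-valued function of independent variables, or of a uniformly random permutation. Suppose that changing one variable, or swapping two entries, changes $Y$ by at most $c$, and that $Y\ge y$ can always be certified by $dy$ variables or entries. Then
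\begin{equation}\label{eq:tal}
\Pb(|Y-\E Y|>t)=O\Big(\exp\Big(-\Omega\Big(\frac{t^2}{c^2d(\E Y+t)}\Big)\Big)\Big).
\end{equation}

Let $\cP$ be a family of $q\ge1$ disjoint sets of size at most $\alpha$. For a set $S$ write
\[
r(S)=\max_{V\in\cP}|S\cap V|,\qquad d(S)=|K(S)\cap K(\cP)|,\qquad P(S)=2^{d(S)-\binom{|S|}2}.
\]
Thus $P(S)$ is the probability that $S$ is independent, given that all members of $\cP$ are.

\begin{lemma}\label{lem:overlap}
Let $U\subseteq[n]$ have size $m$ and let $u$ be an admissible size. Consider sums of $P(S)$ over $u$-subsets $S$ of $U$.
\begin{itemize}
\item[(a)] If $m\ge n^{0.1}$, the sum over $2\le r(S)\le\alpha/20$ is at most $\mu_u(m)L^{O(1)}/m$.
\item[(b)] Let $m\ge n/2$. The sum over $r_0\le r(S)\le0.9\alpha$ is at most $\mu_u(m)qL^{O(1)}n^{-r_0}$ for fixed $r_0\ge2$, and is $n^{-\omega(1)}$ for $r_0=\alpha/20$. The sum over $d(S)\ge2$, $r(S)\le0.9\alpha$ is at most $\mu_u(m)L^{O(1)}n^{-2}$.
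\item[(c)] The sum over $0.9\alpha<r(S)\le u-t$ is at most $qn^{-t+o(1)}$ for $t\in\{0,1,2\}$, and is $n^{-\omega(1)}$ for $t=L^{0.6}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta_r=\min(q,m)(\alpha^22^{r/2}/m)^r$. A random $u$-subset of $U$ contains $v$ given vertices with probability at most $(\alpha/m)^v$. Summing over its possible intersections of size at least $2$ with members of $\cP$, we see that the sum over $r_0\le r(S)\le r_1$ is at most
\[
\mu_u(m)\,(\delta_{r_0}+\dots+\delta_{r_1})\exp(\delta_2+\dots+\delta_{r_1}).
\]
In the same way, the sum over $r(S)=2\le d(S)$ is at most $\mu_u(m)\delta_2^2e^{\delta_2}$. For bounded $r$ we have $\delta_r=\min(q,m)L^{O(1)}m^{-r}$. For larger $r$ we use $2^{r/2}\le m^{1/2}$ in (a) and $2^{r/2}\le n^{0.9}$ in (b). Together with $\mu_u\le n^{O(L^{0.6})}$, this gives (a) and (b).

In (c), suppose $S$ has exactly $v$ vertices outside the member of $\cP$ that it meets most. They form $v(u-v)$ pairs with the rest of $S$, none of which lies in $K(\cP)$. Such sets contribute at most $q\alpha^{\alpha-u}(\alpha n2^{v-u})^v$. Here $\alpha^{\alpha-u}=n^{o(1)}$, and the bracket is $n^{-1+o(1)}$ for $v\le2$ and at most $n^{-0.8+o(1)}$ in general.
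\end{proof}

In particular, if $\cP$ consists of a single large set $V$, then
\begin{equation}\label{eq:single}
\sum\{P(S):S\text{ large},\ S\not\subseteq V,\ |S\cap V|\ge2\}\le n^{\theta-1+o(1)}.
\end{equation}
So the number $X_{1,0}$ of independent $\alpha$-sets has variance $O(\mu_\alpha)$.

A \emph{pattern} is a graph on $a$ of the vertices with at most one edge. It \emph{occurs} if it is an induced subgraph of $G$. The next lemma is Bollob\'as's packing argument \cite{Bol}.

\begin{lemma}\label{lem:pack}
Consider a family of patterns whose expected number of occurrences is $\nu\ge n^{1+90\gamma}$. With probability $1-O(\exp(-n^{1+60\gamma}))$, at least $(1-n^{-10\gamma})\nu$ of them occur and pairwise share at most one vertex.
\end{lemma}

\begin{proof}
Let $Y$ be the largest size of such a collection. Discarding all occurrences that share two vertices with another one, \eqref{eq:single} gives $\E Y\ge(1-n^{\theta-1+o(1)})\nu$. Now apply \eqref{eq:tal} with $c=1$ and $d=\binom a2$.
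\end{proof}

The failure probability allows a union bound over $e^{O(n)}$ families, and we use this without further comment.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Proof strategy}

We prove three statements.
\begin{itemize}
\item[(A)] If $w=o(L^2)$, then whp no $k\in\cK$ has $|F_k-\tau|\le w$.
\item[(B)] Whp, $\chi(G)>k$ for every $k\in\cK$ with $F_k\le\tau-L^{7/4}$.
\item[(C)] Whp, $\chi(G)\le k$ for every $k\in\cK$ with $F_k\ge\tau+3L^{7/4}$.
\end{itemize}
By Lemma~\ref{lem:gibbs}(b) below, wvhp $F_k$ increases on $\cK$ and crosses $\tau$ there. For $k<\min\cK$ we have $C_k(M)\le C_{k+1}(M)$ for every matching $M$. Indeed, halving a largest class multiplies the probability that a partition is a colouring by $2^{\Omega(L^2)}$, and this operation is at most $n^2$-to-one. So (A)--(C) imply Theorem~\ref{thm:main}, and they do so for any threshold of the form $\tau+o(L^2)$.

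\subsection{Random matchings}

Given $G$ and $k\in\cK$, the \emph{Gibbs measure} $\langle\cdot\rangle$ picks a matching $M$ of $G$ with probability $C_k(M)/W_k$. Part (c) of the next lemma says that no short list of vertices is left uncovered unusually often. Its proof, which exposes the edges at one vertex last, is in the spirit of \cite{JKV}.

\begin{lemma}\label{lem:gibbs}
The following hold wvhp, simultaneously for all $k\in\cK$.
\begin{itemize}
\item[(a)] Every set $U$ with $|U|\ge\rho n-n/L$ contains at least $(1-n^{-10\gamma})\mu_a(|U|)\ge n^{1+90\gamma}$ independent $a$-sets.
\item[(b)] There are fewer than $0.6n/\alpha$ disjoint large independent sets, and
\[
|F_{k_0}|\le n^{1-9\gamma},\qquad\langle M\text{ is not typical}\rangle\le\exp(-n^{1-2\gamma}),\qquad F_{k+1}-F_k=\beta+o(1).
\]
\item[(c)] $\langle T\subseteq U(M)\rangle\le(\rho+n^{-\gamma/2})^{|T|}$ for all $T\subseteq[n]$ with $|T|\le n^{\gamma/2}$.
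\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:pack}, since $\mu_a\rho^a=n^{1+\theta-\eta+o(1)}$.

(b) For $j\sim0.6n/\alpha$ we have $\log\E X_{0,j}=n(0.6b\theta-\psi(0.6)+o(1))=-\Omega(n)$. This gives the first claim. Building matchings one set at a time, (a) gives $X_{0,j}\ge(1-n^{-10\gamma})^j\,\E X_{0,j}$ for $j\le j_0+n^{0.6}$. With \eqref{eq:annealed}, this yields $F_{k_0}\ge-n^{1-10\gamma}$.

By Markov's inequality, wvhp $X_{0,j}\le e^{\sqrt n}\,\E X_{0,j}$ for all $j$, and $X_{i,0}=0$ for $i\ge n^{1-10\gamma}$. By \eqref{eq:ratio}, summing over the $\alpha$-sets of a matching and passing from $k_0$ to $k$ then changes weights by a factor $\exp(O(n^{1-9\gamma}L^2))$; the first of these steps alone costs $\exp(O(n^{1-10\gamma}L^2))$. So \eqref{eq:annealed} gives the upper bound on $F_{k_0}$ and the bound for atypical matchings. The last claim now follows from \eqref{eq:ratio} and \eqref{eq:typical}.

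(c) Let $|U|=m$ with $|m-\rho n|\le n/L$. Call $v\notin U$ \emph{poor for $U$} if fewer than $(1-n^{-10\gamma})\binom m{a-1}2^{-\binom a2}$ independent $a$-subsets of $U\cup\{v\}$ contain $v$. Given $G[U]$, the vertices outside $U$ are poor independently, each with some probability $p(U)$. Fix $h=\lfloor n/L\rfloor$ such vertices, and apply Lemma~\ref{lem:pack} to the $a$-sets consisting of one of them and $a-1$ vertices of $U$. This gives $\E[p(U)^h]=O(\exp(-n^{1+60\gamma}))$. So wvhp $p(U)\le\exp(-n^\gamma)$ for all such $U$.

Fix $T$ and $v\in T$. The Gibbs measure conditioned on $T\subseteq U(M)$ depends only on $G-T$. Expose $G-v$ first and apply Markov's inequality. Except with probability $O(\exp(-n^\gamma/2))$, the typical $M$ for which $v$ is poor for $U(M)\setminus T$ have conditional measure at most $\exp(-n^\gamma/2)$. This holds wvhp for all $k$, $T$ and $v$ at once.

We now use induction on $|T|$. We may assume that $\langle T\subseteq U(M)\rangle\ge\rho^{|T|}$, so atypical matchings remain negligible after conditioning. Adding to $M$ an independent $a$-set that meets $T$ exactly in $v$ gives a matching that covers $v$ and avoids $T\setminus\{v\}$. By \eqref{eq:ratio} and \eqref{eq:typical}, and since $\lambda\binom m{a-1}2^{-\binom a2}\approx aj_0/(\rho n)=(1-\rho)/\rho$,
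\[
\langle T\setminus\{v\}\subseteq U(M)\rangle\ge\Big(1+\frac{1-\rho}\rho-o(n^{-\gamma/2})\Big)\langle T\subseteq U(M)\rangle.\qedhere
\]
\end{proof}

We record a consequence of (c). Let $\Gamma$ be a family of at least $\sqrt n$ sets of size $i\in\{1,2\}$, with each vertex in at most $\alpha$ of them. Then
\begin{equation}\label{eq:generic}
\big\langle U(M)\text{ contains more than }(\rho^i+n^{-\gamma/4})|\Gamma|\text{ members of }\Gamma\big\rangle\le\exp(-n^{\Omega(1)}).
\end{equation}
To see this, count the $h$-tuples of disjoint members inside $U(M)$, where $h=\lfloor n^{\gamma/2}/2\rfloor$. Their mean number is at most $(|\Gamma|(\rho+n^{-\gamma/2})^i)^h$. On the event in \eqref{eq:generic} there are at least $((\rho^i+n^{-\gamma/4})|\Gamma|-2\alpha h)^h$.

\begin{proof}[Proof of (A)]
We may assume $w\ge L$. Obtain $G^+$ from $G$ by deleting the edges inside a uniformly random $\alpha$-set $S$. The law of $G^+$ has density $X_{1,0}/\mu_\alpha$, so its total variation distance from $\Gnh$ is $O(\mu_\alpha^{-1/2})$.

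By \eqref{eq:single}, with probability $1-n^{-\Omega(1)}$ the only new large independent sets are subsets of $S$. In that case $0\le F_k(G^+)-F_k(G)=O(L)$ for all $k\in\cK$. For any given $k$, the quantity $\langle S\subseteq U(M)\rangle$ has average $\approx\rho^\alpha$ over $S$, and it is always $\lesssim\rho^\alpha$ by Lemma~\ref{lem:gibbs}(c). So it is at least $\rho^\alpha/2$ with probability $1-n^{-\Omega(1)}$, and then $W_k(G^+)\ge n^{1-\theta-o(1)}W_k(G)$. We apply this to the at most three values of $k$ with $|F_k(G)-\tau|\le\beta$.

Repeat the operation $h=\lceil\sqrt w\rceil$ times, obtaining $G_1,\dots,G_h$. Each $G_i$ is within $n^{-\Omega(1)}$ of $\Gnh$ in total variation, so whp all steps behave as above. Every $F_k$ then moves by $o(L^2)$ in total. So only one $k$ can ever satisfy $|F_k(G_i)-\tau|\le w$, and it does so for $O(w/L)=o(h)$ values of $i$. Averaging over $i$ proves (A).
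\end{proof}

\subsection{The lower bound on $\chi(\Gnh)$}\label{sec:lower}

For $k\in\cK$ consider the following \emph{planting experiment}. Take $G\sim\Gnh$ and draw $M$ from the Gibbs measure. Then draw a partition $R$ of $U(M)$ into $k-|M|$ small sets, with probability $2^{-|K(R)|}/C_k(M)$. Put $\pi=M\cup R$, and obtain $G^*$ from $G$ by deleting the edges in $K(R)$.

The sizes of the parts of $R$, in random order, are the variables $\xi_i$ of \eqref{eq:llt} conditioned on an event of probability at least $1/n$. Given the sizes, $R$ is uniform. In particular $|K(R)|\approx f$ wvhp.

Each pair $(G^*,\pi)$ arises from exactly $2^{|K(R)|}$ graphs $G$. So for every function $h\ge0$,
\begin{equation}\label{eq:plant}
\E\sum_{\pi}h(G,\pi)=\E\big[W_k(G)\,h(G^*,\pi)\big].
\end{equation}
The sum is over the $k$-colourings of $G$ that consist of a matching and small sets.

We will also draw a second partition $\pi'=M'\cup R'$, independently given $G$, and obtain $G^{**}$ by deleting the edges in $K(R)\cup K(R')$. Let $x(G)=(N-2e(G))/\sqrt N$, where $e(G)$ is the number of edges. Then $\E e^{tx(G)}=e^{t^2/2+o(1)}$ for $t=O(L)$.

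\begin{lemma}\label{lem:shift}
Wvhp,
\[
x(G^*)=x(G)+\sigma+o(1/L)\qquad\text{and}\qquad F_k(G^*)\ge F_k(G)+s-o(1).
\]
Also, wvhp either $|K(R)\cap K(R')|>L^7$, or the same holds for $G^{**}$ with $2\sigma$ and $2s$ in place of $\sigma$ and $s$.
\end{lemma}

\begin{proof}
Condition on $G$, on a typical $M$ and on the sizes in $R$, and let $U=U(M)$. Each pair in $U$ lies in $K(R)$ with probability $\approx f/(\rho^2N)$. For any set $\Gamma$ of pairs, \eqref{eq:tal} applies to $|\Gamma\cap K(R)|$ with $c=2\alpha$ and $d=2$. Wvhp every set $U$ spans $\frac12\binom{|U|}2+O(n^{3/2})$ edges. So $\approx f/2$ edges are deleted, which gives the first claim.

Let $M''$ be a typical matching of $G$ such that $U''=U(M'')$ satisfies $|U\cap U''|\approx\rho^2n$. By \eqref{eq:generic}, applied to $U$ and to its complement, such matchings have Gibbs measure $1-o(1)$. Lemma~\ref{lem:pack} provides $\approx\rho^2\binom a2\mu_a\rho^a$ subsets of $U''$ of size $a$ that pairwise share at most one vertex, and each of which spans exactly one edge, lying inside $U$. Such a set becomes independent if its edge is in $K(R)$. By \eqref{eq:tal}, wvhp this happens to
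\[
\approx\binom a2\mu_a\rho^a\frac fN=\frac s\lambda\ge n^{90\gamma}
\]
of them. Each vertex lies in at most $n$ of the sets, so wvhp it lies in at most $n^\gamma$ that become independent.

For $r\le L^3$ we can therefore add $r$ disjoint ones to $M''$ in at least $(1-o(1))(s/\lambda)^r/r!$ ways. By \eqref{eq:typical}, the resulting matchings of $G^*$ have total weight at least $(1-o(1))e^sC_k(M'')$. Different $M''$ give different matchings. By Markov's inequality, wvhp the estimate holds for a set of $M''$ of Gibbs measure $1-o(1)$. This gives the second claim.

For $G^{**}$, do the same with $R$ and with $R'$. The two collections of new independent sets have at most $|K(R)\cap K(R')|$ members in common, and so do the two sets of deleted edges.
\end{proof}

\begin{proof}[Proof of (B)]
By \eqref{eq:plant},
\[
\E\sum_\pi e^{\tau-F_k(G)-\sigma x(G)}=\E\exp\big(\tau+F_k(G)-F_k(G^*)-\sigma x(G^*)\big).
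\]
The last integrand is always at most $e^{\tau-\sigma x(G)}$, whose second moment is $e^{O(L^2)}$. By the Cauchy--Schwarz inequality we may therefore assume any event that holds wvhp. Lemma~\ref{lem:shift} gives
\begin{equation}\label{eq:firstupper}
\E\sum_\pi e^{\tau-F_k(G)-\sigma x(G)}\le(1+o(1))\,\E e^{-\sigma x(G)-\sigma^2/2}=1+o(1).
\end{equation}
If $F_k\le\tau-L^{7/4}$ and $|x(G)|\le\sqrt L$, then a single colouring contributes at least $\exp(L^{7/4}/2)$ to the sum. By Markov's inequality, whp this happens for no $k\in\cK$. Whp $|x(G)|\le\sqrt L$, and every colouring consists of a matching and small sets. This proves (B).
\end{proof}

\subsection{The upper bound on $\chi(\Gnh)$}

The number of colours we need is itself random, so we treat all $k\in\cK$ together. Let $H(t)$ be $0$ for $t\le\tau+L^{7/4}$, be $1$ for $t\ge\tau+2L^{7/4}$, and be linear in between. Put $\phi(t)=H(t)-H(t-\beta)$. By Lemma~\ref{lem:gibbs}(b), wvhp
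\begin{equation}\label{eq:unity}
\sum_{k\in\cK}\phi(F_k+t)=1+o(1)\qquad\text{for }0\le t\le2s.
\end{equation}

\begin{proposition}\label{prop:main}
There are random variables $Z_k\ge0$, for $k\in\cK$, such that $Z_k>0$ implies $\chi(G)\le k$, and
\begin{itemize}
\item[(a)] $\sum_{k\in\cK}\E[\phi(F_k)Z_k]\ge1-o(1)$,
\item[(b)] $\sum_{k\in\cK}\E[\phi(F_k)Z_k^2]\le1+o(1)$.
\end{itemize}
\end{proposition}

With \eqref{eq:unity}, the proposition gives $\E\sum_k\phi(F_k)(Z_k-1)^2=o(1)$. So whp some $k$ has both $\phi(F_k)>0$ and $Z_k>0$. For this $k$ we have $\chi(G)\le k$ and $F_{k-1}<\tau+3L^{7/4}$. This proves (C), and so Theorem~\ref{thm:main} follows once we have proved Proposition~\ref{prop:main}.

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}

\subsection{Good colourings and the random variable $Z_k$}

We say that a set \emph{touches} a family $\cP$ if it contains a pair from $K(\cP)$.

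\begin{definition}
A class $V$ of a colouring is \emph{loose} if some admissible independent set $S\not\subseteq V$ has $|S\cap V|>\alpha/20$. A $k$-colouring is \emph{nice} if all its classes are admissible, its large classes form a typical matching, and at most $n^{0.1}$ classes are loose. A nice $k$-colouring $\pi$ is \emph{good} if at most $2^{L^{3/2}}$ nice $k$-colourings have more than $k/100$ classes that touch $\pi$.
\end{definition}

We set
\[
Z_k=\one\{|x(G)|\le\sqrt L\}\;e^{\tau-F_k(G)-\sigma x(G)}\;\#\{\text{good $k$-colourings of }G\}.
\]

Call a partition $\pi=M\cup R$ into $k$ parts \emph{regular} if $M$ is typical, all parts are admissible, there are $(\kappa_i+o(1))k$ parts of size $\alpha-i$ for each $i\ge1$, and $\sum_{V\in\pi}e^{\alpha-|V|}=O(k)$. Given a typical $M$, the planting experiment produces a regular $\pi$ with probability $1-n^{-\omega(1)}$. This follows from $p_{\alpha-i}=2^{-i^2/2+O(i+1)}$ and Hoeffding's inequality.

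\begin{lemma}\label{lem:good}
Let $\pi=M\cup R$ be regular, and let $G_\pi$ be $\Gnh$ with the edges in $K(\pi)$ deleted. There is an increasing event of probability $1-O(n^{-1+2\gamma})$ on which
\begin{itemize}
\item[(a)] $\pi$ is a good colouring of $G_\pi$, and
\item[(b)] no independent $\alpha$-set, and at most $n^{\theta-\gamma}$ independent $a$-sets, contain two or more pairs from $K(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:overlap} with $\cP=\pi$. Call a set $S$ \emph{scattered} if $r(S)\le\alpha/20$, and \emph{attached} to a part $V$ if $|S\setminus V|\le L^{0.6}$. A \emph{move} is a pair $(v,V)$, with $V\in\pi$ and $v\notin V$, such that $v$ has at most $2L^{0.6}$ neighbours in $V$. Its \emph{source} is the part containing $v$ and its \emph{target} is $V$. It is \emph{free} if $v$ has no neighbour in $V$. We show that each of the following increasing events fails with probability at most $n^{-1+o(1)}$.
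\begin{itemize}
\item[(i)] Every admissible independent set is scattered or attached to a part.
\item[(ii)] There are at most $n^{0.1}$ moves, of which at most $L^{3/2}$ are free. The sources and targets of the moves are all distinct.
\item[(iii)] For $1\le\ell\le n^{0.9}$, there are no $\ell$ disjoint scattered admissible independent sets with all but $2\ell L^{0.6}$ of their vertices in a union of $\ell$ parts.
\item[(iv)] There is no $k$-colouring with admissible classes in which more than $n^{0.9}$ classes are scattered, more than $k/100$ touch $\pi$, and all but $2n^{0.1}$ are scattered or belong to $\pi$.
\end{itemize}

For (i), use Lemma~\ref{lem:overlap}(b) and (c).

For (ii), each pair $(v,V)$ is a move with probability $n^{-2+o(1)}$, and the expected number of free moves is at most $n\sum_V2^{-|V|}=O(L)$. Order the parts. The pairs whose source precedes their target depend on disjoint sets of edges, and so do the others, so Chernoff's bound applies to both counts. Any two pairs $(v,V)$ depend on at most one common edge, and there are $n^{3+o(1)}$ ways to choose two that involve a common part. This gives (ii).

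For (iii), a scattered admissible set contains at least $(0.95-o(1))\alpha^2/2$ pairs outside $K(\pi)$. The expected number of configurations is thus at most
\[
k^\ell\,n^{O(\ell L^{0.6})}\,(\ell+1)^{\ell\alpha}\,n^{-(0.95-o(1))\ell\alpha}\le n^{-0.04\ell\alpha}.
\]

For (iv), let $J$ be the set of parts of $\pi$ that the colouring does not use. Write $|J|=\ell=yk>n^{0.9}$ and $m=|V(J)|$. The at most $2n^{0.1}$ exceptional classes can be chosen in $\exp(n^{0.1+o(1)})$ ways. Fix the sizes of the scattered classes and choose them one at a time, giving an extra weight $n^{0.05}$ to each one that touches $\pi$. While $m'\ge n^{0.1}$ vertices remain, Lemma~\ref{lem:overlap}(a) bounds the weighted sum of $P(S)$ for the next class by $\mu_u(m')(1+n^{0.05}L^{O(1)}/m')$. The last $n^{0.1}$ vertices cost a further factor $\exp(n^{0.1+o(1)})$.

Up to a factor $\exp(n^{0.1+o(1)})$, we are therefore counting colourings of an unconditioned random graph. We bound their expected number by evaluating the generating function at $z=\alpha2^\alpha\le n^2$, where $\sum_{u\le\alpha}w_u(z)=O(\mu_\alpha(z/n)^\alpha)$. The weighted expectation for a given $J$, multiplied by the number $\binom k\ell$ of sets $J$ of that size, is at most
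\[
e^{n^{0.1+o(1)}}\binom k\ell\frac{m!}{\ell!\,n^m}\,O(\mu_\alpha)^\ell\,n^{\alpha\ell-m}.
\]
Let $\Xi=\frac bk\sum_{V\in J}(\alpha-|V|-1+\theta)$. By regularity and Jensen's inequality, $\Xi\le by\log(O(1)/y)$. Since $m\sim yn$ and $kL\sim bn$, Stirling's formula bounds the last display by
\begin{equation}\label{eq:exponent}
\exp\big(n\big[\Xi-(1-o(1))\,y\log(e/y)\big]\big).
\end{equation}
If $y$ is less than a small constant $y_0$, this is at most $e^{-ny/2}$, because $b<1/2$. If $y_0\le y\le1-1/300$, it is $e^{-\Omega(n)}$, by Lemma~\ref{lem:profile} applied to any limit of the size profile of $J$. If $y>1-1/300$, the same lemma shows that \eqref{eq:exponent} is at most $e^{o(n)}$. In this last case at least $k/300$ scattered classes touch $\pi$, so removing the extra weights gains a factor $e^{-\Omega(n)}$. This proves the bound for (iv).

Now assume (i)--(iv). If an admissible independent set $S$ is attached to $V$, then $(v,V)$ is a move for every $v\in S\setminus V$. So every loose part of $\pi$ is a target, and $\pi$ is nice.

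Let $\pi'$ be a nice $k$-colouring with more than $k/100$ classes that touch $\pi$, and suppose that it has $\ell$ scattered classes. Its other classes are attached to distinct parts, so exactly $\ell$ parts have no class attached to them. By (ii), each of these parts has at most one vertex in an attached class. The scattered classes therefore contain at least $\ell(\alpha-L^{0.6}-1)$ vert ices of these parts, and at most $2\ell L^{0.6}$ others. By (iii), $\ell=0$ or $\ell>n^{0.9}$.

A class attached to $V$ but different from $V$ is loose, unless it contains $V$, in which case $V$ is a target. So there are at most $2n^{0.1}$ such classes, and (iv) forces $\ell=0$. Thus $\pi'$ arises from $\pi$ by carrying out some moves. No target is a source, so all these moves are free. This leaves at most $2^{L^{3/2}}$ possibilities for $\pi'$, and proves (a).

For (b), consider the large independent sets that contain two pairs from $K(R)$. Among those with $r(S)\le0.9\alpha$, Lemma~\ref{lem:overlap}(b) bounds the expected number of $\alpha$-sets by $n^{\theta-2+o(1)}$ and that of $a$-sets by $n^{\theta-1+o(1)}$. Those with $0.9\alpha<r(S)\le|S|-2$ have expected number $n^{-1+o(1)}$. Any other such set is an $a$-set consisting of a part of $R$ and one further vertex, and so corresponds to a free move. Markov's inequality completes the proof.
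\end{proof}

\subsection{The first moment}

By \eqref{eq:plant}, the sum in Proposition~\ref{prop:main}(a) equals
\begin{equation}\label{eq:first}
\sum_{k\in\cK}\E\Big[\phi(F_k(G^*))\,e^{\tau+F_k(G)-F_k(G^*)-\sigma x(G^*)}\;;\ \pi\text{ is good in }G^*,\ |x(G^*)|\le\sqrt L\Big].
\end{equation}
Let $\Pb_1$ be the law obtained by tilting $G$ by $e^{-\sigma x(G)}$. Under $\Pb_1$ the edges are independent with probability $1/2+O(L/n)$, and whp $x(G)=-\sigma+o(\sqrt L)$. Events that hold wvhp still do so under $\Pb_1$, by the Cauchy--Schwarz inequality.

Draw $G$ from $\Pb_1$. Then draw $k\in\cK$ with probability proportional to $\phi(F_k(G)+s)$, and run the planting experiment for this $k$. We will show that whp
\begin{equation}\label{eq:goal}
\pi\text{ is good in }G^*\qquad\text{and}\qquad\Delta:=F_k(G^*)-F_k(G)=s+o(1).
\end{equation}
On this event and that of Lemma~\ref{lem:shift}, the exponential in \eqref{eq:first} is $(1+o(1))e^{-\sigma x(G)-\sigma^2/2}$, and $\phi(F_k(G^*))=\phi(F_k(G)+s)+o(1)$. Only boundedly many $k$ have $\phi(F_k(G)+s)>0$, so \eqref{eq:unity} and \eqref{eq:goal} give Proposition~\ref{prop:main}(a).

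Since $|\cK|=O(n^{1-9\gamma})$, we may discard any event that has probability $O(n^{-1+2\gamma})$ for each fixed $k$. Fix $k$ and condition on a regular $\pi$. The law of $G$ is then that of $\Gnh$ conditioned on the sets of $M$ being independent, tilted by the increasing function $e^{-\sigma x}/W_k$. By Harris's inequality, $G^*$ satisfies the event of Lemma~\ref{lem:good} with probability $1-O(n^{-1+2\gamma})$. This gives the first part of \eqref{eq:goal}.

Call a large set \emph{new} if it is independent in $G^*$ but not in $G$. Lemma~\ref{lem:good}(b) controls the new sets that span two or more edges of $G$. Given $G$, $k$, $M$ and the sizes in $R$, a set spanning exactly one edge is new with probability $\approx f/(\rho^2N)$ if this edge lies inside $U(M)$, and is otherwise never new. So with probability $1-n^{-\Omega(1)}$ there is no new $\alpha$-set.

Let $Y$ be the number of new $a$-sets that span exactly one edge of $G$. Under $\Pb_1$, the expected number of all $a$-sets that span one edge is $\approx\binom a2\mu_a$. By Lemma~\ref{lem:pack}, wvhp $\gtrsim(1-\rho^2)\binom a2\mu_a$ of them have their edge not inside $U(M)$. Hence, for an event $\cA_0$ that holds wvhp,
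\begin{equation}\label{eq:EY}
\E_1[Y\one_{\cA_0}]\lesssim\binom a2\mu_a\frac fN=\frac s{\lambda\rho^a}=n^{\theta+o(1)}.
\end{equation}
In particular, with probability $1-n^{-\Omega(1)}$ there are at most $n^{1-90\gamma}$ new sets. We assume this from now on.

Every matching of $G^*$ consists of a matching $M''$ of $G$ together with some number $r$ of new sets. We bound their total weight, divided by $W_k(G)$, in three ranges.

\emph{Atypical $M''$.} Each new set multiplies the weight by $e^{O(L)}$. So by Lemma~\ref{lem:gibbs}(b) these contribute $o(1)$.

\emph{Typical $M''$ and $r\le n^{\gamma/4}$.} By Lemma~\ref{lem:gibbs}(c), any given $r$ disjoint new sets contribute at most $((1+n^{-\Omega(1)})\lambda\rho^a)^r$. As $\lambda\rho^an^{\theta-\gamma}=o(1)$, the total is at most $\exp((1+n^{-\Omega(1)})\lambda\rho^aY+o(1))$.

\emph{Typical $M''$ and $n^{\gamma/4}<r\le n^{1-90\gamma}$.} Fix $k$, and condition on $\pi$ and on the sets of $M''$ being independent in $G$. By Harris's inequality, $r$ given disjoint sets in $U(M'')$ are independent in $G^*$ with probability at most $\prod P(S)$, where $\cP=\pi$. This remains true after tilting by a further factor $1/W_k$. New sets touch $R$, and by Lemma~\ref{lem:overlap} the sum of $P(S)$ over the $a$-sets $S\subseteq U(M'')$ that touch $R$ is at most $\mu_a\rho^aL^{O(1)}/n+n^{o(1)}\le L^{O(1)}/\lambda$. So the expected contribution is at most $\sum_{r>n^{\gamma/4}}L^{O(r)}/r!$, and wvhp the contribution is $o(1)$.

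Together with Lemma~\ref{lem:shift}, this shows that on an event $\cA\subseteq\cA_0$ of probability $1-n^{-\Omega(1)}$,
\[
s-o(1)\le\Delta\le(1+n^{-\Omega(1)})\lambda\rho^aY+o(1).
\]
Since $s=O(L^2)$, \eqref{eq:EY} gives $\E_1[(\Delta-s)\one_\cA]\le o(1)$. Hence $\Delta=s+o(1)$ whp. This proves \eqref{eq:goal}.

\subsection{The second moment}

We first estimate the overlap of a random partition with a fixed family.

\begin{lemma}\label{lem:poisson}
Fix a typical matching $M$ and a family $\cP$ of disjoint sets of size at most $\alpha$. Draw $R$ as in the planting experiment, and let $D=|K(R)\cap K(\cP)|$. Let $\cA$ be the event that all parts of $R$ are admissible and at most $k/100$ of them touch $\cP$. Then
\[
\E[2^D;\cA]\le\exp\Big(\frac{f\,|K(\cP)\cap K(U(M))|}{\rho^2N}+o(1)\Big)\qquad\text{and}\qquad\E[2^D;\cA,\,D>L^6]\le e^{-L^3}.
\]
\end{lemma}

\begin{proof}
Write $2^D=\sum_{B\subseteq R}\prod_{S\in B}(2^{d(S)}-1)$. We have
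\[
\Pb(B\subseteq R)=2^{-|K(B)|}\,C_k(M\cup B)/C_k(M).
\]
So \eqref{eq:many} gives
\[
\E[2^D;\cA]\le(1+o(1))\sum_{h\le k/100}e^{2h^2\alpha^2/n}\frac{\Lambda^h}{h!},\qquad\text{where}\quad\Lambda=\sum_S\frac{\ell\,p_{|S|}}{\binom m{|S|}}\big(2^{d(S)}-1\big).
\]
The last sum is over the small admissible subsets of $U(M)$. By \eqref{eq:typical}, the sets with $d(S)=1$ contribute $\lesssim f|K(\cP)\cap K(U(M))|/(\rho^2N)=O(L^2)$. By Lemma~\ref{lem:overlap}, the others contribute at most
\[
kL^{O(1)}n^{-2}+kn^{1+o(1)}/\mu_{\alpha-2}(m)=n^{-1+o(1)}+n^{\eta-\theta+o(1)}=o(1).
\]
The factor $e^{2h\alpha^2/n}$ is at most $n^{0.06}$, and $e^{2h^2\alpha^2/n}=1+o(1)$ for $h\le n^{1/3}$. So the terms with $h\ge L^3$ sum to less than $e^{-L^3}/2$, even with $2\Lambda$ in place of $\Lambda$. The first bound follows.

If $D>L^6$, then the family $B$ of all parts that touch $\cP$ has more than $L^3$ members, and $2^D\le\prod_{S\in B}2(2^{d(S)}-1)$. This gives the second bound.
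\end{proof}

Expand $Z_k^2$ as a sum over ordered pairs of good colourings. Call a pair \emph{close} if one of the two has more than $k/100$ classes that touch the other, and \emph{far} otherwise.

\emph{Close pairs.} Their number is at most $2^{L^{3/2}+1}$ times the number of good colourings. If $\phi(F_k)Z_k>0$, then $\tau-F_k-\sigma x\le-L^{7/4}+O(L^{3/2})$. So by \eqref{eq:firstupper}, close pairs contribute at most $|\cK|\exp(-L^{7/4}/2)=o(1)$ to the sum in Proposition~\ref{prop:main}(b).

\emph{Far pairs.} We use the experiment with two partitions. Let
\[
D=|K(R')\cap K(\pi)|+|K(R)\cap K(M')|.
\]
Each triple $(G^{**},\pi,\pi')$ arises from $2^{|K(R)|+|K(R')|-D}$ graphs $G$. Let $\cA_1$ be the event that $M$ and $M'$ are typical, all parts are admissible, and the pair is far. As in \eqref{eq:plant}, the far pairs contribute at most
\begin{equation}\label{eq:second}
\sum_{k\in\cK}\E\Big[2^D\,\phi(F_k(G^{**}))\,e^{2\tau+2F_k(G)-2F_k(G^{**})-2\sigma x(G^{**})}\;;\ \cA_1\Big].
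\end{equation}
The exponential is always at most $e^{2\tau-2\sigma x(G)}$, whose second moment is $e^{O(L^2)}$. Apply Lemma~\ref{lem:poisson} first to $R'$ with $\cP=\pi$, and then to $R$ with $\cP=M'$. This shows that the outcomes with $D>2L^6$ contribute $o(1)$ to \eqref{eq:second}. On the remaining outcomes $2^D\le e^{O(L^6)}$, so we may assume any event that holds wvhp.

In particular we assume the conclusion of Lemma~\ref{lem:shift} for $G^{**}$. By \eqref{eq:generic}, we may also assume that
\begin{equation}\label{eq:genericpair}
|K(\pi)\cap K(U(M'))|\lesssim\rho^2\Big(f+j_0\binom a2\Big)\qquad\text{and}\qquad|K(M')\cap K(U(M))|\lesssim\rho^2j_0\binom a2.
\end{equation}
This event does not involve $R'$, and its second part does not involve $R$. The same two applications of Lemma~\ref{lem:poisson} now give
\begin{equation}\label{eq:overlapmean}
\E\big[2^D;\cA_1,\eqref{eq:genericpair}\bigm|G\big]\le\exp(\sigma^2+2s+o(1)).
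\end{equation}

Write $F_k(G^{**})=F_k(G)+2s+t$, where $t\ge-o(1)$. The function $\phi$ is $L^{-7/4}$-Lipschitz, so
\[
\phi(F_k(G^{**}))\,e^{-2t}\le(1+o(1))\,\phi(F_k(G)+2s)+o(1)\,e^{-d_k},
\]
where $d_k$ is the distance from $F_k(G)+2s$ to the support of $\phi$. By \eqref{eq:unity} and Lemma~\ref{lem:gibbs}(b), the right-hand side sums over $k$ to $1+o(1)$. Using \eqref{eq:overlapmean} and $2\tau=\sigma^2+2s$, we conclude that \eqref{eq:second} is at most
\[
(1+o(1))\,e^{\sigma^2+2s}\;\E\,e^{2\tau-4s-2\sigma x(G)-4\sigma^2}+o(1)=(1+o(1))\,\E\,e^{-2\sigma x(G)-2\sigma^2}=1+o(1).
\]
This proves Proposition~\ref{prop:main}(b), and with it Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

By (A)--(C), it is enough to compute, for each $k$, an estimate of $W_k$ that is at most $e^{o(L^2)}W_k$, and is at least $e^{-o(L^2)}W_k$ when $k\in\cK$. We then output the least $k$ for which the estimate reaches $e^\tau$. The numbers $C(m,\ell)$ can be computed in polynomial time, and all large independent sets can be listed in time $n^{O(\log n)}$. Whp there are at most $2\mu_\alpha$ of size $\alpha$ and at most $n^2$ of size $a$. The algorithm stops if it exceeds its time bound.

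\subsection{Counting matchings of $a$-sets}

We use the following result of Alev and Lau \cite{AL}, which builds on Oppenheim's theorem \cite{Opp}. Consider a pure simplicial complex whose facets have size $j\ge2$. The \emph{link graph} of a face $M$ has as vertices the elements that extend $M$, two being adjacent if they extend $M$ jointly. Suppose that the link graphs of all faces of size at most $j-2$ are connected. Suppose also that, for each face of size $j-2$, simple random walk on its link graph has second largest eigenvalue at most $1/j$. Then the walk on facets that deletes a uniformly random element and adds a uniformly random admissible one has spectral gap at least $1/j^2$.

\begin{lemma}\label{lem:count}
Whp the following holds for every family $A$ of disjoint independent $\alpha$-sets and every $j\le j_0+n/L^3$. Given the list of independent $a$-sets, $X_{0,j}(G-V(A))$ can be approximated to within a factor $2$ in polynomial time, with failure probability $2^{-n}$.
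\end{lemma}

\begin{proof}
We first show that whp every independent $a$-set shares two or more vertices with only $L^{O(1)}$ others. By Lemma~\ref{lem:overlap} with $q=1$, and since $\mu_a\le n^{2-\Omega(1)}$, whp any two independent $a$-sets share at most $3$ or at least $a-1$ vertices. Also, whp no independent $a$-set has two outside vertices that each have at most one neighbour in it, as the expected number of such configurations is $\mu_an^{-2+o(1)}$. So each independent $a$-set shares $a-1$ vertices with at most $a$ others.

Next, whp there is no sunflower of $\lceil L\rceil$ independent $a$-sets whose kernel has size $2$ or $3$, since the expected number is at most $n^3(8a^2\mu_a/n^2)^L$. Given a pair of vertices, take a maximal family of independent $a$-sets that pairwise share exactly this pair. It has fewer than $L$ members, and every other independent $a$-set through the pair contains a third vertex of one of them. Each triple lies in $O(L^2)$ independent $a$-sets. So the pair lies in $O(L^4)$, as required.

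Now consider the complex whose faces are the families of at most $j$ disjoint independent $a$-sets in $G-V(A)$. By Lemma~\ref{lem:gibbs}(a), it is pure, and the link graph of each face of size at most $j-2$ has diameter at most $2$ and minimum degree at least $n^{1+90\gamma}$. Its adjacency matrix is $J-B^{\mathsf T}B+Q$, where $J$ is the all-ones matrix, $B$ is the incidence matrix of vertices and sets, and $Q_{S,T}=\max(|S\cap T|-1,0)$. We have shown that the row sums of $Q$ are $L^{O(1)}$. So the second largest eigenvalue of the random walk is at most $L^{O(1)}n^{-1-90\gamma}<1/j$.

The complex has $e^{O(n)}$ facets, so we can sample an almost uniform facet in polynomial time. In $G-V(A)$, the ratio $(i+1)X_{0,i+1}/X_{0,i}$ is the mean number of extensions of a uniform family of size $i$. This number always lies in $[1,n^2]$. Estimating these ratios by sampling, and multiplying them, proves the lemma.
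\end{proof}

Summing over all $A$ and $j$, we approximate in time $2^{O(\mu_\alpha)}$ a part of $W_k$ that includes all typical matchings. By Lemma~\ref{lem:gibbs}(b), this proves the first statement of Theorem~\ref{thm:alg}.

\subsection{Using all the $\alpha$-sets}

Now let $\theta<1/2$. Then whp the family $\mathcal H$ of all independent $\alpha$-sets is pairwise disjoint. Let $W_k'$ be the total weight of the matchings that contain $\mathcal H$. We show that whp the typical matchings have total weight at most $n^2W_k'$, for all $k\in\cK$. The term $A=\mathcal H$ then suffices, which gives the second statement. (We may assume that $W_k'$ is dominated by matchings with at most $j_0+n/L^3$ sets of size $a$, since the others have total weight at most $\exp(-n^{1-2\gamma})W_k$.)

Fix a family $A$ of at most $2\mu_\alpha$ disjoint $\alpha$-sets. The event $\mathcal H=A$ is the intersection of the event that these sets are independent with an increasing event. Write a typical matching as $(A\setminus O)\cup M_0\cup M_1$. Here $O\subseteq A$, the $a$-sets in $M_0$ avoid $V(A)$, and those in $M_1$ meet $V(O)$. By \eqref{eq:ratio} and \eqref{eq:typical}, its weight is at most
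\[
C_k(A\cup M_0)\;n^{(\theta-\eta-1+o(1))|O|}\;\big((1+n^{-\Omega(1)})\lambda\big)^{|M_1|}.
\]
Condition on $\mathcal H=A$ and on the sets of $M_0$ being independent, and tilt by the increasing function $1/W_k'$. By Harris's inequality, the sets of $M_1$ are all independent with probability at most $\prod P(S)$, where $\cP=O$.

We now sum over $M_1$. For each $v\in V(O)$, the available sets through $v$ that do not touch $O$ have $\sum\lambda P(S)\le(1-\rho)/\rho+o(1)$. By Lemma~\ref{lem:overlap}, the available sets that touch $O$ have $\sum\lambda P(S)=o(|O|)$. So the sum over $M_1$ is at most $(1/\rho+o(1))^{\alpha|O|}=n^{(\eta+o(1))|O|}$.

Finally we sum over $M_0$ and $O$. Given $\mathcal H=A$, the expected total weight of the typical matchings, divided by $W_k'$, is at most
\[
\big(1+n^{\theta-1+o(1)}\big)^{2\mu_\alpha}=1+o(1).
\]
Markov's inequality and a union bound over $k\in\cK$ complete the proof of Theorem~\ref{thm:alg}. \qed

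\section{Discussion}\label{sec:disc}

Our theorems leave out up to about 8\% of the integers. The condition $\mu_\alpha\ge n^{0.07}$ is used only to ensure that $\eta<\theta$. This inequality says that independent $(\alpha-1)$-sets are still plentiful after the optimal number of them has been removed, and numerically it holds down to $\theta\approx0.06$. We expect Theorem~\ref{thm:main} to extend to $\theta>x_0\approx0.029$, the point at which the optimal profile changes \cite{HP}. Below $x_0$ a third class size may be needed, because the vertices left uncovered by a near-maximum matching should span fewer than $n^2$ independent $(\alpha-2)$-sets. The condition $\mu_\alpha\le n^{1-\epsilon}$ ensures, among other things, that planting creates no new $\alpha$-sets.

For $\mu_\alpha>n^{1/2}$ the $\alpha$-sets overlap, and our algorithm simply tries all choices among them. These choices should interact very weakly with the rest of the matching.

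\begin{conjecture}
Under the hypotheses of Theorem~\ref{thm:main}, $\chi(\Gnh)$ can whp be computed in time $n^{O(\log n)}$.
\end{conjecture}

Lastly, there should be a similar formula for the cochromatic number, with large cliques allowed in the matching. Together with Theorem~\ref{thm:main}, it would give the exact value of the difference studied in \cite{H24,Pet}. The main obstacle is that the analogue of $W_k$ is not monotone in the edges, so our uses of Harris's inequality would have to be replaced.

\end{document}
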